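\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zp}{\widehat{\mathbb{Z}}_p}
\newcommand{\CP}{\mathbb{C\mkern1mu P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Syp}{\mathrm{Sp}}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}
\title[Exponents of homotopy groups]{Exponents of the homotopy groups\\
of the unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every odd prime $p$ and every $n$ the number
$p^{n-1}(n-1)!$ annihilates the $p$-torsion in all homotopy groups of
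$\SU(n)$. In fact, the power map of this degree is null-homotopic on the
$2n$-fold loop space of the $p$-completion of $\SU(n)$, and no power of
$p$ of smaller valuation has this property on any iterated loop space.
This determines the $H$-space exponents of all classical groups at odd
primes. The $2$-torsion in the homotopy groups of $\SU(n)$ is annihilated
by $2^{4n-5}$.
\end{abstract}

\maketitle

\section*{Introduction}
Beyond the stable range the homotopy groups of a compact Lie group are as
inaccessible as those of the spheres. One can nevertheless ask for a number
that annihilates all of their $p$-torsion at once. For the sphere
$\Sph^{2m-1}$ and an odd prime $p$ the best such number is $p^{m-1}$, by
the work of Gray \cite{gray}, Selick \cite{selick}, and Cohen, Moore, and
Neisendorfer \cite{cmn}, \cite{neisendorfer}. The purpose of this paper is
to extend the theorem of Cohen, Moore, and Neisendorfer from the spheres to
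the unitary groups.

The first nonstable group $\pi_{2n}\SU(n)$ is cyclic of order $n!$
\cite{bott}. P\"uttmann and Rigas \cite{pr} showed geometrically why $n!$
annihilates it, using the generators of the last stable group
$\pi_{2n-1}\U(n)$. Algebraic representatives are by now known to exist in
all degrees, for the unitary groups \cite{banecki} as well as for the
spheres \cite{abh}, but these results say nothing about orders. Let
$p^{\exp_p X}$ be the largest order of a $p$-torsion element in $\pi_*X$
and let $\nu$ be the $p$-adic valuation. From the $v_1$-periodic homotopy
groups \cite{davis}, Davis and Sun \cite{ds} obtained
\begin{gather*}
  \exp_p\SU(n) \ge n-1+\nu\bigl(\lfloor n/p\rfloor!\bigr).
\end{gather*}
For odd $p$, Davis and Theriault \cite{dt} proved the upper bound
\begin{gather*}
  e(n) = n-1+\nu\bigl((n-1)!\bigr)
\end{gather*}
for $n$ up to about $p^2+p$. For larger $n$ their bound, the best one known
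to us, is quadratic in $n$.

Our main result is that $\exp_p\SU(n)\le e(n)$ holds for all $n$ and all
odd $p$ (Theorem\,\ref{t:main}). The exponent therefore grows linearly, and
the upper and lower bounds differ by at most $n/p$. Like the theorem for
spheres, the result holds on the level of spaces: the $p^{e(n)}$-th power
map of $\Omega^{2n}\SU(n)$ is null-homotopic at $p$. In this form it is
optimal for every $n$, however often one loops (Theorem\,\ref{t:sharp}).
Whether the order $p^{e(n)}$ is always attained by a map from a sphere is a
question that we do not decide.

The proof is short. The group $\U(n)$ is built from the spheres
$\Sph^1,\Sph^3,\ldots,\Sph^{2n-1}$. If one passes through them one at a time,
the losses add up to a quadratic bound. We use an unstable Adams operation
to separate the spheres from each other by Lagrange interpolation, so that
the sum is replaced by a maximum. The generators of the last stable groups
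then bring the estimate down to the optimal value.

Finally, we obtain linear bounds at the prime $2$, and we determine the
optimal powers at odd primes for the symplectic and orthogonal groups and
for two families of symmetric spaces.

\smallskip

In what follows, spaces are pointed, $X_p$ is the $p$-completion of $X$
\cite{bk}, and $\Zp$ is the ring of $p$-adic integers. We use the same
letter for a map and its completion. Since $\SU(n)$ and $\U(n)$ have the same
double loop space, we pass freely between the two groups.

\medskip

\section{The tower of the unitary groups}
\label{s:tower}

\subsection{Exponents}
For a CW-complex $A$ and an integer $N\ge 2$ we put
\begin{gather*}
  P(X) = [\Sigma^N\! A, X_p].
\end{gather*}
This is an abelian group and a module over $\Z_{(p)}$. The fibrations that
occur below induce long exact sequences of such groups. For $A=\Sph^0$ we
have $P(X)=\pi_N(X)\otimes\Zp$. At the other extreme one can take for $A$
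a CW-model of $\Omega^N X_p$. This shows that an integer $d$ annihilates
$P(X)$ for all $A$ if and only if the $d$-th power map of $\Omega^N X_p$ is
null-homotopic. The \emph{$H$-space exponent} $\Exp_p X$ is the least $e$
such that this holds for $d=p^e$ and some $N$, and hence for all larger $N$.

\subsection{The odd dimensional spheres}
Let $[d]$ denote the self-map of a sphere of degree $d$. The following
lemma collects the known facts about spheres that we need.

\begin{lem}
\label{l:spheres}
Let $N\ge 2m$.
\begin{enumerate}
\item[(a)] If $p$ is odd then $p^{m-1}$ annihilates $P(\Sph^{2m-1})$, and
$[d]$ induces multiplication by $d$ on this group. The second statement
holds for all $N\ge 2$.
\item[(b)] If $p=2$ and $A=\Sph^0$ then $4^{m-1}$ annihilates
$P(\Sph^{2m-1})$, and $[d]$ induces multiplication by $d$ for all positive
$d\equiv 0,1 \bmod 4$.
\end{enumerate}
\end{lem}

\begin{proof}
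Let $p$ be odd. By \cite{cmn} and \cite{neisendorfer}, the $p$-th power map
of $\Omega^2\Sph^{2j+1}$ factors $p$-locally through the double suspension
$\Sph^{2j-1}\to\Omega^2\Sph^{2j+1}$. Hence the $p^{m-1}$-th power map of
$\Omega^N\Sph^{2m-1}$ factors through $\Omega^{N-2m+2}\Sph^1$, which is
contractible. Localization and completion agree here because the homotopy
groups involved are finite. The space $\Sph^{2m-1}_p$ is an $H$-space
\cite{adams}. Its multiplication induces both the addition of degrees and
the addition in $P(\Sph^{2m-1})$. This proves (a).

The first statement in (b) is a theorem of James \cite{james}. For the
second let $\iota$ be the identity of $\Sph^{2m-1}$. The Whitehead product
$[\iota,\iota]$ is annihilated by $2$. Thus $[\iota,[\iota,\iota]]$ is
annihilated by $2$, and by $3$ because of the Jacobi identity. It follows
that all iterated Whitehead products of $\iota$ with at least three factors
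vanish. For multiples $\beta_1,\beta_2$ of $\iota$, Hilton's formula
\cite{hilton} therefore reduces to
\begin{gather*}
  (\beta_1+\beta_2)\circ\alpha
  = \beta_1\circ\alpha+\beta_2\circ\alpha+[\beta_1,\beta_2]\circ H_0(\alpha).
\end{gather*}
With $w=[\iota,\iota]\circ H_0(\alpha)$ we get inductively
$[d]\circ\alpha=d\alpha+\lfloor d/2\rfloor w$. Hilton's formula for
$([\iota,\iota]+[\iota,\iota])\circ H_0(\alpha)$ gives $2w=0$, and the claim
follows.
\end{proof}

\subsection{Adams operations}
\label{s:adams}
Let $G(m)$ be one of the series $\U(m)$, $\Syp(m)$, $\SO(m)$ and let $k>1$
be an integer prime to $p$. The Galois action on \'etale homotopy types
provides self-maps $\psi$ of the spaces $BG(m)_p$ with the following two
properties (see Sullivan \cite{sullivan} and Friedlander
\cite{friedlander}). They commute up to homotopy with the maps induced by
the inclusions $G(m)\subset G(m+1)$. They act by $k^j$ on
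$H^{2j}(BG(m)_p;\Zp)\otimes\Q$, and consequently on
$\pi_{2j}(BG(m)_p)\otimes\Q$.

Fix $n$. Starting at $BG(n)_p$ and going downwards, we replace the maps
\begin{gather*}
  \cdots\to BG(n-2)_p\to BG(n-1)_p\to BG(n)_p
\end{gather*}
by fibrations. By the covering homotopy property we can deform the maps
$\psi$, again from the top, so that they commute strictly with these
fibrations. Then $\psi$ acts on the fibers $(G(m)/G(l))_p$, $l\le m\le n$,
and in particular on the groups $G(m)_p$. It commutes with the maps in all
the completed bundles
\begin{gather}
\label{e:bundle}
  G(m-1)/G(l) \to G(m)/G(l) \to G(m)/G(m-1).
\end{gather}
We regard $P(-)$ of each of these spaces as a module over
$\Lambda=\Z_{(p)}[t]$, where $t$ acts as $\psi_*$.

\subsection{The last stable groups}
Let $q_m:\U(m)\to\Sph^{2m-1}$ be the projection to the last column. The
group $\pi_{2m-1}\U(m)$ is infinite cyclic, and it has a generator $\eta_m$
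with
\begin{gather}
\label{e:degree}
  q_m\circ\eta_m\simeq[(m-1)!].
\end{gather}
This follows from Bott's theorem \cite{bott}. Explicit maps $\eta_m$ can be
found in \cite{pr}.

\begin{lem}
\label{l:eta}
The self-map $\psi$ of $\Sph^{2m-1}_p=(\U(m)/\U(m-1))_p$ has degree $k^m$,
and $\psi\circ\eta_m\simeq\eta_m\circ[k^m]$.
\end{lem}

\begin{proof}
The group $\pi_{2m-1}(\U(m)_p)=\pi_{2m}(B\U(m)_p)$ is torsion free, so
$\psi$ acts on it by $k^m$. This is the second statement. The first follows
from it, since $q_m$ commutes with $\psi$ and is injective on $\pi_{2m-1}$.
\end{proof}

\medskip

\section{Interpolation along a filtration}
\label{s:interpolation}
It is a familiar principle in $K$-theory that Adams operations with
different eigenvalues split a filtration up to bounded torsion. The
eigenspaces modulo $p$ of the unstable operations were used by Wilkerson
\cite{wilkerson} to decompose Lie groups into products; see also \cite{mnt}.
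We need a quantitative form of the principle that also separates
eigenvalues which are congruent modulo $p$.

Let $\lambda_1,\ldots,\lambda_s$ be distinct integers and put
\begin{gather*}
  f_i=\prod_{j<i}(t-\lambda_j),\quad g_i=\prod_{j>i}(t-\lambda_j),\quad
  b_i=\nu\bigl(f_i(\lambda_i)\bigr),\quad c_i=\nu\bigl(g_i(\lambda_i)\bigr).
\end{gather*}
Lagrange's formula for the constant polynomial reads
$1=\sum_i f_ig_i/\bigl(f_i(\lambda_i)g_i(\lambda_i)\bigr)$. Hence there are
units $u_i\in\Z_{(p)}$ such that for $e\ge\max_i(b_i+c_i)$ the identity
\begin{gather}
\label{e:lagrange}
  p^e=\sum_{i=1}^s u_i\,p^{\,e-b_i-c_i}f_i\,g_i
\end{gather}
holds in $\Lambda$.

\begin{lem}
\label{l:interpolation}
Let $a_1,\ldots,a_s$ be nonnegative integers.
\begin{enumerate}
\item[(a)] If $e\ge a_i+b_i+c_i$ for all $i$, then $p^e$ lies in the product
of the ideals $(t-\lambda_i,p^{a_i})$ of $\Lambda$.
\item[(b)] Let $0=F_0\subset F_1\subset\ldots\subset F_s=V$ be
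$\Lambda$-modules such that $t-\lambda_i$ annihilates $F_i/F_{i-1}$, and let
$\delta_1,\ldots,\delta_s$ be nonzero integers. Suppose that for every $i$
and every $y\in F_i$ there is an element $z\in V$ with
\begin{gather*}
  \delta_i y-z\in F_{i-1},\qquad tz=\lambda_i z,\qquad p^{a_i}z=0.
\end{gather*}
If $e\ge\nu(\delta_i)+\max(a_i,b_i)+c_i$ for all $i$, then $p^eV=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Each of the polynomials $p^{a_i}f_ig_i$ lies in the product of the ideals,
so (a) follows from (\ref{e:lagrange}).

For (b) let $x\in V$. The element $y=g_ix$ lies in $F_i$. Choose $z$ for
this $y$. Since $f_i$ annihilates $F_{i-1}$, we have
\begin{gather*}
  \delta_i\,f_ig_i\,x=f_i\,z=f_i(\lambda_i)\,z.
\end{gather*}
The right hand side is annihilated by $p^{\max(a_i-b_i,0)}$. By assumption,
\begin{gather*}
  e-b_i-c_i\ge\nu(\delta_i)+\max(a_i-b_i,0).
\end{gather*}
Thus every summand in (\ref{e:lagrange}) annihilates $x$.
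\end{proof}

In our applications the $\lambda_i$ are consecutive powers of $k$. From now
on $k$ is a primitive root modulo $p^2$ if $p$ is odd, and $k=5$ if $p=2$.
We put
\begin{gather*}
  \gamma(d)=\nu\bigl((k-1)(k^2-1)\cdots(k^d-1)\bigr),\qquad \gamma(0)=0.
\end{gather*}
For $s$ consecutive powers of $k$ we then have $b_i=\gamma(i-1)$ and
$c_i=\gamma(s-i)$.

\begin{lem}
\label{l:gamma}
We have $\gamma(d)+\gamma(d')\le\gamma(d+d')$. If $p$ is odd then
\begin{gather*}
  \gamma(d)\le\tfrac{p}{(p-1)^2}\,d\le d.
\end{gather*}
If $p=2$ then $2d\le\gamma(d)\le 3d$.
\end{lem}

\begin{proof}
For odd $p$ the valuation $\nu(k^j-1)$ is $1+\nu(j)$ if $p-1$ divides $j$
and zero otherwise. Hence $\gamma(d)=l+\nu(l!)$ with
$l=\lfloor d/(p-1)\rfloor$. For $p=2$ we have $\nu(5^j-1)=2+\nu(j)$ and
$\gamma(d)=2d+\nu(d!)$. All statements follow from these formulas, since
$\nu(l!)\le l/(p-1)$ and $l!\,l'!$ divides $(l+l')!$.
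\end{proof}

\medskip

\section{The nonstable homotopy groups of $\SU(n)$ at odd primes}
\label{s:odd}
In this section $p$ is odd. By (\ref{e:degree}) the bundle
$\U(m)\to\Sph^{2m-1}$ has a section up to the factor $(m-1)!$. Theriault
\cite{theriault} introduced the use of such maps for exponent estimates, and
they are also the source of the bounds in \cite{dt}. Applied successively for
$m=n,n-1,\ldots,2$, they cost a factorial at every step. In
Lemma\,\ref{l:interpolation}\,(b) only the largest of these factorials
enters.

Consider the filtration of $V=P(\U(n))$ by the images $F_m$ of the groups
$P(\U(m))$. We have $F_1=0$ and $F_n=V$. The sequence of $\Lambda$-modules
\begin{gather}
\label{e:exact}
  P(\U(m-1))\longrightarrow P(\U(m))
  \stackrel{q_{m*}}{\longrightarrow} P(\Sph^{2m-1})
\end{gather}
is exact. Hence $F_m/F_{m-1}$ is a subquotient of $P(\Sph^{2m-1})$, and $t$
acts on it as $k^m$ by Lemma\,\ref{l:eta} and Lemma\,\ref{l:spheres}.

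\begin{thm}
\label{t:main}
Let $p$ be an odd prime and $n\ge 2$. The $p^{n-1}(n-1)!$-th power map of
$\Omega^{2n}\SU(n)_p$ is null-homotopic. In particular, $p^{n-1}(n-1)!$
annihilates the $p$-torsion in all homotopy groups of $\SU(n)$.
\end{thm}

\begin{proof}
Let $A$ be arbitrary and $N\ge 2n$. For $2\le m\le n$ and
$\tilde y\in P(\U(m))$ put
\begin{gather*}
  \tilde z=\eta_{m*}\,q_{m*}\,\tilde y\in P(\U(m)).
\end{gather*}
By Lemma\,\ref{l:spheres}\,(a), equation (\ref{e:degree}), and
Lemma\,\ref{l:eta} we have
\begin{gather*}
  p^{m-1}\tilde z=0,\qquad
  q_{m*}\bigl((m-1)!\,\tilde y-\tilde z\bigr)=0,\qquad
  t\tilde z=k^m\tilde z.
\end{gather*}
Because (\ref{e:exact}) is exact, the images $y$ and $z$ in $V$ satisfy
$(m-1)!\,y-z\in F_{m-1}$. Thus Lemma\,\ref{l:interpolation}\,(b) applies to
the filtration $0=F_1\subset\ldots\subset F_n$. For the step $F_m/F_{m-1}$ the
data are
\begin{gather*}
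  \lambda=k^m,\quad a=m-1,\quad \delta=(m-1)!,\quad
  b=\gamma(m-2),\quad c=\gamma(n-m).
\end{gather*}
Lemma\,\ref{l:gamma} gives $b\le a$ and $c\le n-m$. Therefore
\begin{gather*}
  \nu(\delta)+\max(a,b)+c
  \le \nu\bigl((n-1)!\bigr)+(m-1)+(n-m)=e(n),
\end{gather*}
and $p^{e(n)}$ annihilates $V$. The case $N=2n$ is the first statement. The
case $A=\Sph^0$ is the second statement for the groups $\pi_N\SU(n)$ with
$N\ge 2n$. The remaining groups are stable and torsion free.
\end{proof}

Since $\nu(n!)=\lfloor n/p\rfloor+\nu(\lfloor n/p\rfloor!)$, the comparison
with the lower bound of \cite{ds} yields:

\begin{cor}
\label{c:linear}
For all odd primes $p$ and all $n\ge 2$,
\begin{gather*}
  e(n)-\lfloor n/p\rfloor\le\exp_p\SU(n)\le e(n)\le\tfrac{p}{p-1}\,(n-1).
\end{gather*}
\end{cor}

To see that Theorem\,\ref{t:main} cannot be improved we use the following
results of Bousfield \cite[Sections 7 and 8]{bousfield}. There is a homotopy
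functor $\Phi$ from pointed spaces to spectra that preserves finite products,
commutes with $\Omega$, and takes $X\to X_p$ to an equivalence. Let $G$ be a
simply connected compact Lie group, and let $M$ be the module of primitive
elements in $K^{-1}(G;\Zp)=\widetilde K^0(\Sigma G;\Zp)$. Then
\begin{gather}
\label{e:bousfield}
  K^{-1}(\Phi G;\Zp)\approx M/\theta M.
\end{gather}
Here $\theta$ is $\tfrac1p$ times the $p$-th Adams operation of
$\widetilde K^0(\Sigma G;\Zp)$. For example, $\theta=p$ for $G=\Sph^3$. What
remains to be done is an elementary computation.

\begin{thm}
\label{t:sharp}
For all odd primes $p$ and all $n\ge 2$,
\begin{gather*}
  \Exp_p\SU(n)=n-1+\nu\bigl((n-1)!\bigr).
\end{gather*}
\end{thm}

\begin{proof}
In view of Theorem\,\ref{t:main} we only have to show that $e\ge e(n)$ if the
$p^e$-th power map of some $\Omega^N\SU(n)_p$ is null-homotopic. Since $\Phi$
preserves products, it takes this map to $p^e$ times the identity of
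$\Sigma^{-N}\Phi\SU(n)$. By (\ref{e:bousfield}) we get $p^eM\subset\theta M$.

For $\zeta\in\Sph^1$ and a line $\ell\subset\C^n$ let $\rho(\zeta,\ell)$ be the
unitary map that is multiplication by $\zeta$ on $\ell$ and the identity on
$\ell^\perp$. The formula $\rho(\zeta,\ell)\rho(\zeta,\ell_0)^{-1}$ defines a
map $\Sigma\CP^{n-1}\to\SU(n)$. Together with the Bott isomorphism it induces
a homomorphism
\begin{gather*}
  M\longrightarrow M'=\widetilde K^0(\CP^{n-1};\Zp)=y\,\Zp[y]/(y^n),
\end{gather*}
where $1+y$ is the class of the tautological line bundle. The class of the
defining representation of $\SU(n)$ is primitive and is sent to $\pm y$. The
operation $\theta$ corresponds to the $p$-th Adams operation of $M'$, that is,
to the substitution $y\mapsto(1+y)^p-1$. We conclude that $p^ey$ lies in the
image of this substitution.

On $M'\otimes\Q$ the substitution is invertible, and the preimage of $y$ is
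\begin{gather*}
  (1+y)^{1/p}-1=\sum_{j=1}^{n-1}
  \frac{(1-p)(1-2p)\cdots(1-(j-1)p)}{p^j\,j!}\;y^j.
\end{gather*}
Hence $p^e$ times this polynomial has coefficients in $\Zp$. The coefficient
of $y^{n-1}$ in the sum has valuation $-e(n)$, so $e\ge e(n)$.
\end{proof}

\begin{rem}
For $N\ge 2n$ the space $\Omega^N\SU(n)_p$ has finite homotopy groups. It
thus has a CW-model with finite skeleta, and a self-map that is
null-homotopic on all skeleta is null-homotopic. Consequently, for every
$N\ge 2n$ there is a finite complex $A$ such that $[\Sigma^N\!A,\SU(n)_p]$
contains an element of order exactly $p^{e(n)}$. An improvement of the upper
bound in Corollary\,\ref{c:linear} would have to use a property of spheres
that other finite complexes do not have.
\end{rem}

The first part of Lemma\,\ref{l:interpolation} applies to the complex Stiefel
manifolds. It shows that their exponents exceed that of the top sphere by an
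amount that is at most linear in the number of frame vectors.

\begin{prp}
For odd $p$ and $1\le s\le n$,
\begin{gather*}
  \Exp_p\bigl(\U(n)/\U(n-s)\bigr)\le n-1+\tfrac{p}{(p-1)^2}\,(s-1).
\end{gather*}
\end{prp}

\begin{proof}
Let $N\ge 2n$. By the exact sequences of the bundles (\ref{e:bundle}), the
module $P(\U(n)/\U(n-s))$ is annihilated by the product of the ideals
$(t-k^m,p^{m-1})$ with $n-s<m\le n$. By Lemma\,\ref{l:interpolation}\,(a) and
Lemma\,\ref{l:gamma} this product contains $p^{\,n-1+\gamma(s-1)}$.
\end{proof}

\medskip

\section{The prime $2$}
\label{s:two}
At the prime $2$ the optimal exponents are not known even for the spheres.
Bounds for Lie groups of low rank are given in \cite{theriault}. Passing
through the spheres one at a time again gives a quadratic bound in general.
The argument of the previous section gives a linear one, which is the correct
order of growth by \cite{ds}. We do not claim that the constants below are
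optimal. In this section $p=2$, $k=5$, and $A=\Sph^0$.

\begin{thm}
\label{t:two}
For $n\ge 2$ the number $2^{4n-5}$ annihilates the $2$-torsion in all homotopy
groups of $\SU(n)$.
\end{thm}

\begin{proof}
We may assume $N\ge 2n$ and repeat the proof of Theorem\,\ref{t:main}, with
$\eta_m$ replaced by $\eta_m\circ[2]$ for $m\ge 3$. The degrees that occur are
$5^m$ and the numbers $\delta=1$ for $m=2$ and $\delta=2(m-1)!$ for $m\ge 3$.
All of them are congruent to $0$ or $1$ modulo $4$. Thus
Lemma\,\ref{l:spheres}\,(b) can take the place of
Lemma\,\ref{l:spheres}\,(a), with $a=2(m-1)$. We have
$\nu(\delta)\le m-1\le n-1$, and Lemma\,\ref{l:gamma} gives
\begin{gather*}
  \max(a,b)+c\le 2+\gamma(m-2)+\gamma(n-m)\le 2+\gamma(n-2)\le 3n-4.
\end{gather*}
The claim now follows from Lemma\,\ref{l:interpolation}\,(b).
\end{proof}

The other classical groups are not retracts of unitary groups at the prime
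$2$ in general, so we treat their own towers.

\begin{prp}
\label{p:two}
The number $2^{10n}$ annihilates the $2$-torsion in all homotopy groups of
$\Syp(n)$. The number $2^{15n}$ annihilates the $2$-torsion in $\pi_N\SO(n)$
for all $N\ge 2n$.
\end{prp}

\begin{proof}
Let $I_m=(t-5^m,4^{m-1})\subset\Lambda$. By
Lemma\,\ref{l:interpolation}\,(a) and Lemma\,\ref{l:gamma},
\begin{gather}
\label{e:ideal}
  2^{5s}\in I_1I_2\cdots I_s .
\end{gather}
By Lemma\,\ref{l:spheres}\,(b), the ideal $I_m$ annihilates the $2$-primary
part of $\pi_r\Sph^{2m-1}$ for $r\ge 2m$ if $t$ acts through $[5^m]$.

We determine the degree of $\psi$ on the spheres $G(j)/G(j-1)$. The
homomorphisms
\begin{gather*}
  \pi_{4j}B\Syp(j)\to\pi_{4j-1}\Sph^{4j-1}
  \quad\text{and}\quad
  \pi_{2m}B\SO(2m)\to\pi_{2m-1}\Sph^{2m-1}
\end{gather*}
are rationally surjective. The homomorphism
$\pi_{2m}\Sph^{2m}\to\pi_{2m}B\SO(2m)$ is injective, since the tangent bundle
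of $\Sph^{2m}$ has nonzero Euler class. Hence in both series $\psi$ has degree
$5^m$ on each sphere of dimension $2m-1$ or $2m$.

For $N\ge 4n$ it follows that $P(\Syp(n))$ is annihilated by
$I_2I_4\cdots I_{2n}$, and thus by $2^{10n}$. For smaller $N$ the groups
$\pi_N\Syp(n)$ are stable and their torsion has order at most~$2$.

For the even dimensional spheres we use the $2$-primary exact sequence
\begin{gather*}
  \pi_{N-1}\Sph^{2m-1}\stackrel{E}{\longrightarrow}\pi_N\Sph^{2m}
  \stackrel{H}{\longrightarrow}\pi_N\Sph^{4m-1}
\end{gather*}
of James \cite{james}. The map $[d]$ of $\Sph^{2m}$ is compatible with $[d]$
on the left and with $[d^2]$ on the right. Therefore $I_mI_{2m}$ annihilates
$P(\Sph^{2m})$ for $N\ge 4m$. The group $\SO(n)$ is built from
$\Sph^1,\ldots,\Sph^{n-1}$. For $N\ge 2n$ the module $P(\SO(n))$ is thus
annihilated by a product of ideals $I_m$ with $m<n$, in which each ideal
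occurs at most three times. By (\ref{e:ideal}) this product contains
$2^{15n}$.
\end{proof}

\medskip

\section{Complex conjugation and the exponents\\
of $\Syp(n)$, $\SO(n)$, and two families of symmetric spaces}
\label{s:conjugation}
Let $p$ be odd again. Complex conjugation splits $P(\SU(n))$ into eigenspaces
$P^+(\SU(n))$ and $P^-(\SU(n))$. Its action on the first homotopy groups is
described in \cite{pr}. We first determine which of the two eigenspaces
carries the exponent. The $H$-space exponent of an eigenspace is defined as
in Section\,\ref{s:tower}, and we put $e(1)=0$.

\begin{lem}
\label{l:eigenspaces}
Let $n\ge 2$. For $\epsilon=(-1)^{n-1}$ the inclusion induces an isomorphism
$P^\epsilon(\SU(n-1))\to P^\epsilon(\SU(n))$. The $H$-space exponent of
$P^\epsilon(\SU(n))$ is $e(n)$ for $\epsilon=(-1)^n$ and $e(n-1)$ for
$\epsilon=(-1)^{n-1}$.
\end{lem}

\begin{proof}
Conjugation acts on the bundle $\SU(n-1)\to\SU(n)\to\Sph^{2n-1}$ and has
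degree $(-1)^n$ on the base. By Lemma\,\ref{l:spheres}\,(a), the terms of the
long exact sequence that belong to the base have no eigenspace of sign
$(-1)^{n-1}$. This gives the isomorphism. By induction this eigenspace of
$P(\SU(n))$ has $H$-space exponent $e(n-1)$. Since $e(n-1)<e(n)$,
Theorem\,\ref{t:sharp} forces the other eigenspace to have $H$-space exponent
$e(n)$.
\end{proof}

Now let $(G,K)$ be one of the symmetric pairs $(\SU(2n),\Syp(n))$ and
$(\SU(2n+1),\SO(2n+1))$. Its involution $\tau$ differs from complex
conjugation by an inner automorphism. Let $\pi:G\to G/K$ be the projection
and
\begin{gather*}
  \mathcal{C}:G/K\to G,\quad gK\mapsto g\,\tau(g)^{-1}
\end{gather*}
the Cartan embedding. Harris \cite{harris} proved that $\pi\circ\mathcal{C}$
is a homotopy equivalence at every odd prime. Hence $\pi_*$ is surjective for
all $N$, the group $P(K)$ is the kernel of $\pi_*$, and $\mathcal{C}_*$ is
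injective. Since $\mathcal{C}_*\pi_*=1-\tau_*$, we obtain
\begin{gather}
\label{e:harris}
  P(K)\approx P^+(G)\quad\text{and}\quad P(G/K)\approx P^-(G).
\end{gather}

\begin{thm}
\label{t:classical}
For all odd primes $p$ and all $n\ge 1$,
\begin{align*}
  \Exp_p\Syp(n)=\Exp_p\SO(2n+1)=\Exp_p\SO(2n+2)&=e(2n),\\
  \Exp_p\bigl(\SU(2n)/\Syp(n)\bigr)&=e(2n-1),\\
  \Exp_p\bigl(\SU(2n+1)/\SO(2n+1)\bigr)&=e(2n+1).
\end{align*}
In each case the corresponding power of $p$ also annihilates the $p$-torsion
in all homotopy groups.
\end{thm}

\begin{proof}
For all the spaces except $\SO(2n+2)$ the formulas follow from
(\ref{e:harris}) and Lemma\,\ref{l:eigenspaces}. The same two statements with
$A=\Sph^0$ show that the completed higher homotopy groups of such a space are
direct summands of those of $\SU(m)$, where $e(m)$ is the value listed. The
claim about torsion thus follows from Theorem\,\ref{t:main}.

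The characteristic map $\Sph^{2n+1}\to\SO(2n+2)$ of the tangent bundle of
$\Sph^{2n+2}$ projects to a map of degree $2$. Hence
\begin{gather*}
  P(\SO(2n+2))\approx P(\SO(2n+1))\oplus P(\Sph^{2n+1}).
\end{gather*}
The second summand is annihilated by $p^n$ for $N\ge 2n+2$, and for
$A=\Sph^0$ and smaller $N$ it is torsion free. Since $n\le e(2n)$, this settles
the remaining case.
\end{proof}

\begin{cor}
Let $G$ be a compact simple Lie group of classical type with Coxeter
number $h$. For every odd prime $p$ the number $p^{h-1}(h-1)!$ annihilates
the $p$-torsion in $\pi_rG$ for all $r\ge 2$, and
\begin{gather*}
  \Exp_pG=h-1+\nu\bigl((h-1)!\bigr).
\end{gather*}
\end{cor}

\bigskip

\appendix

\section*{Appendix. Some values of the bounds}
The table illustrates Corollary\,\ref{c:linear}. In each entry the first
number is the lower bound of Davis and Sun for $\exp_p\SU(n)$. The second
number is $e(n)$, which is an upper bound for $\exp_p\SU(n)$ and the exact
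value of $\Exp_p\SU(n)$.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|c|ccccc|}
\hline
$p\;\backslash\; n$ & $10$ & $20$ & $50$ & $100$ & $1000$\\
\hline
$3$ & $10,\ 13$ & $21,\ 27$ & $55,\ 71$ & $114,\ 147$ & $1164,\ 1497$\\
$5$ & $9,\ 10$ & $19,\ 22$ & $51,\ 59$ & $103,\ 121$ & $1048,\ 1245$\\
$7$ & $9,\ 10$ & $19,\ 21$ & $50,\ 57$ & $101,\ 115$ & $1021,\ 1163$\\
\hline
\end{tabular}
\end{center}
\medskip
\caption{Lower and upper bounds for $\exp_p\SU(n)$}
\end{table}

\begin{thebibliography}{99}

\bibitem{adams}
J.~F.~Adams, \emph{The sphere, considered as an $H$-space mod $p$},
Quart. J. Math. Oxford (2) \textbf{12} (1961), 52--60.

\bibitem{abh}
A.~Asok, T.~Bachmann, M.~J.~Hopkins, \emph{Algebraic vs.\ analytic: a survey},
arXiv:2607.26190.

\bibitem{banecki}
J.~Banecki, \emph{Algebraic homotopy classes}, arXiv:2402.05205.

\bibitem{bott}
R.~Bott, \emph{The space of loops on a Lie group},
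Michigan Math. J. \textbf{5} (1958), 35--61.

\bibitem{bousfield}
A.~K.~Bousfield, \emph{The $K$-theory localizations and $v_1$-periodic
homotopy groups of $H$-spaces}, Topology \textbf{38} (1999), 1239--1264.

\bibitem{bk}
A.~K.~Bousfield, D.~M.~Kan, \emph{Homotopy limits, completions and
localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{cmn}
F.~R.~Cohen, J.~C.~Moore, J.~A.~Neisendorfer, \emph{The double suspension and
exponents of the homotopy groups of spheres},
Ann. of Math. \textbf{110} (1979), 549--565.

\bibitem{davis}
D.~M.~Davis, \emph{$v_1$-periodic homotopy groups of $\SU(n)$ at odd primes},
Proc. London Math. Soc. (1991), 529--544.

\bibitem{ds}
D.~M.~Davis, Z.-W.~Sun, \emph{A number-theoretic approach to homotopy
exponents of $\SU(n)$}, J. Pure Appl. Algebra \textbf{209} (2007), 57--69.

\bibitem{dt}
D.~M.~Davis, S.~D.~Theriault, \emph{Odd-primary homotopy exponents of compact
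simple Lie groups}, Geom. Topol. Monogr. \textbf{13} (2008), 195--201.

\bibitem{friedlander}
E.~M.~Friedlander, \emph{\'Etale homotopy of simplicial schemes},
Ann. of Math. Studies 104, Princeton University Press, 1982.

\bibitem{gray}
B.~Gray, \emph{On the sphere of origin of infinite families in the homotopy
groups of spheres}, Topology \textbf{8} (1969), 219--232.

\bibitem{harris}
B.~Harris, \emph{On the homotopy groups of the classical groups},
Ann. of Math. \textbf{74} (1961), 407--413.

\bibitem{hilton}
P.~J.~Hilton, \emph{On the homotopy groups of the union of spheres},
J. London Math. Soc. \textbf{30} (1955), 154--172.

\bibitem{james}
I.~M.~James, \emph{On the suspension sequence},
Ann. of Math. \textbf{65} (1957), 74--107.

\bibitem{mnt}
M.~Mimura, G.~Nishida, H.~Toda, \emph{Mod $p$ decomposition of compact Lie
groups}, Publ. Res. Inst. Math. Sci. \textbf{13} (1977), 627--680.

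\bibitem{neisendorfer}
J.~A.~Neisendorfer, \emph{$3$-primary exponents},
Math. Proc. Cambridge Philos. Soc. \textbf{90} (1981), 63--83.

\bibitem{pr}
T.~P\"uttmann, A.~Rigas, \emph{Presentations of the first homotopy groups of
the unitary groups}, Comment. Math. Helv. \textbf{78} (2003), 648--662.

\bibitem{selick}
P.~Selick, \emph{Odd primary torsion in $\pi_k(S^3)$},
Topology \textbf{17} (1978), 407--412.

\bibitem{sullivan}
D.~Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture},
Ann. of Math. \textbf{100} (1974), 1--79.

\bibitem{theriault}
S.~D.~Theriault, \emph{$2$-primary exponent bounds for Lie groups of low
rank}, Canad. Math. Bull. \textbf{47} (2004), 119--132.

\bibitem{wilkerson}
C.~Wilkerson, \emph{Self-maps of classifying spaces}, in: Localization in
group theory and homotopy theory, Lecture Notes in Math. 418, Springer, 1974,
150--157.

\end{thebibliography}

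\end{document}
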